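\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\tr}{tr}

\title[Word maps on $\PSL_2$ are surjective]{Every non-trivial word map on $\PSL_2$ is surjective\\ in characteristic zero}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $K$ be an algebraically closed field of characteristic $0$. Jezernik and S\'anchez proved that every non-trivial double commutator $[[x^k,y^l],[x^m,y^n]]$ is surjective on $\PSL_2(K)$. We give an elementary one-page proof which applies to every non-trivial word.
\end{abstract}

\maketitle

\section{Introduction}

An element $w$ of the free group $F_r$ defines, by substitution, a \emph{word map} $G^r\to G$ on any group $G$. Let $K$ be an algebraically closed field of characteristic $0$, and let $\PSL_2(K)=\SL_2(K)/\{\pm I\}$.

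\begin{theorem}\label{thm}
For every non-trivial $w\in F_r$, the word map $w\colon\PSL_2(K)^r\to\PSL_2(K)$ is surjective. In particular, every non-trivial double commutator $[[x^k,y^l],[x^m,y^n]]$ is surjective on $\PSL_2(K)$.
\end{theorem}

\subsection*{Previous results}
Borel \cite{Bo} proved that non-trivial word maps on connected semisimple groups are dominant. Bandman and Zarhin \cite{BZ} showed that the image of a non-trivial word on $\PSL_2(K)$ contains every semisimple element, so that only the class of non-trivial unipotents is in question. They proved surjectivity for all words outside the second derived subgroup $F_r^{(2)}$. Another proof was given by Gordeev, Kunyavski\u{\i} and Plotkin \cite{GKP1}.

Inside $F_2^{(2)}$, surjectivity was known for particular words and families. These include the recursive sequences of Gnutov and Gordeev \cite{GG} and the double commutators, for which it is the main theorem of Jezernik and S\'anchez \cite{JS}. See \cite{Ra} for recent work on special families. The proof in \cite{JS}, the only one we know for all double commutators, develops a normal form for word values on semisimple pairs. It then computes two explicit polynomials of degrees $3$ and $5$, factors their resultant, and treats three exceptional families of exponents separately. Some of these calculations were verified by computer algebra.

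\subsection*{What is new}
Our proof uses only the multiplication of $2\times2$ matrices and the derivative of a polynomial, and it depends on none of the results above. To our knowledge, Theorem~\ref{thm} for arbitrary words is new. It solves the surjectivity problem for $\PSL_2$ recorded as open in \cite{BZ,JS}.

The approach in \cite{BZ,GKP1,JS} is to find a non-scalar value of $w$ in $\SL_2(K)$ of trace $2$. But a non-scalar value of trace $-2$ has a non-trivial unipotent image in $\PSL_2(K)$ as well. Our observation is that a degree count prevents the two signs from both failing.

The ingredients themselves are known. The computation of the degree of the trace below is a special case of one by Horowitz \cite{Ho}. Keren \cite{Ke} recently combined it with the doubled vanishing of $\tr W-2$ at a point where $W=I$, in order to bound lengths of words in the lower central series. The root count in Lemma~\ref{lem} is the classical proof that a polynomial has at most one totally ramified finite value, familiar from the Riemann--Hurwitz formula and the Mason--Stothers theorem.

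\section{The proof}

\begin{lemma}\label{lem}
Let $W\in\SL_2(K[t])$ have non-constant trace $f$. Then there is $t_0\in K$ such that $W(t_0)$ is non-scalar and has trace $2$ or $-2$.
\end{lemma}

\begin{proof}
Write $W=\left(\begin{smallmatrix}A&B\\ C&D\end{smallmatrix}\right)$. Since $AD-BC=1$,
\begin{equation}\label{eq:disc}
f^2-4=(A-D)^2+4BC .
\end{equation}
Suppose that $W(t_0)$ is scalar at every root $t_0$ of $f^2-4$. At such a root, $A-D$, $B$ and $C$ all vanish, so by \eqref{eq:disc} its multiplicity $e$ is at least $2$. The derivative $(f^2-4)'=2ff'$ then vanishes at $t_0$ to order at least $e-1\ge e/2$. So does $f'$, because $f(t_0)=\pm2\neq0$.

The multiplicities $e$ add up to $2\deg f$. Hence $f'$ has at least $\deg f$ roots, counted with multiplicity. This is impossible: in characteristic $0$, the polynomial $f'$ is non-zero of degree $\deg f-1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm}]
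\emph{Step 1: the form of the word.}
The image of a word map contains the identity and is closed under conjugation. It does not change when $w$ is conjugated, and it cannot grow when words are substituted for the letters of $w$. Since $F_r$ embeds in $F_2=\langle x,y\rangle$, we may assume that $w\in F_2$. After conjugation, $w$ is either a non-zero power of one letter or
\begin{equation}\label{eq:word}
w=x^{a_1}y^{b_1}\cdots x^{a_s}y^{b_s},\qquad s\ge1,\quad\text{all } a_i,b_i\neq0 .
\end{equation}
In the first case, substituting $xy$ or $(xy)^{-1}$ for that letter gives a positive power of $xy$. So we may assume \eqref{eq:word}.

\smallskip
\emph{Step 2: a family of values with non-constant trace.}
Put
\[
X=\begin{pmatrix}1&1\\0&1\end{pmatrix},\qquad
Y=\begin{pmatrix}1&0\\t&1\end{pmatrix},\qquad
W=w(X,Y)\in\SL_2(K[t]).
\]
For all integers $a,b$,
\[
X^aY^b=\begin{pmatrix}1&a\\0&1\end{pmatrix}+t\begin{pmatrix}ab&0\\b&0\end{pmatrix}.
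\]
So the coefficient of $t^s$ in $W$ is a product of $s$ lower triangular matrices with diagonals $(a_ib_i,0)$. Its trace is $\prod_i a_ib_i\neq0$. Thus $f=\tr W$ has degree $s\geq1$.

\smallskip
\emph{Step 3: the family meets every non-trivial class of $\PSL_2(K)$.}
Two non-scalar matrices in $\SL_2(K)$ with the same trace are conjugate in $\SL_2(K)$. Indeed, both are similar to the companion matrix of their common characteristic polynomial, and a conjugating matrix can be rescaled to have determinant $1$.

Let $g\in\SL_2(K)$ with $g\neq\pm I$. If $\tr g\neq\pm2$, let $t_0$ be a root of $f-\tr g$. If $\tr g=\pm2$, take $t_0$ from Lemma~\ref{lem}. In both cases $W(t_0)$ is non-scalar and has the same trace as $g$ or $-g$, so it is conjugate to $g$ or $-g$. Since $W(t_0)=w(X,Y(t_0))$, the image of $g$ in $\PSL_2(K)$ is a value of $w$.
\end{proof}

\section{Remarks}

\begin{remark}
Both signs are needed in Lemma~\ref{lem}. For $w=xyx^{-1}y^{-1}$ we have $f=t^2+2$, so trace $2$ occurs only at $t=0$, where $W=I$. For $w=(xy)^2$ we have $f=(t+2)^2-2$, so trace $-2$ occurs only at $t=-2$, where $W=-I$.

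The sign is irrelevant in $\PSL_2(K)$. Whether every non-trivial word takes a non-scalar value of trace $+2$ in $\SL_2(K)$ is a separate question \cite{GKP2}, which we do not address. For double commutators, the computations in \cite{JS} give this additional information.
\end{remark}

\begin{remark}
For a word of the form \eqref{eq:word}, we used the characteristic only to know that $2$, $s$ and $\prod_i a_ib_i$ are non-zero in $K$. The same proof therefore works over algebraically closed fields of characteristic $p\nmid 2s\prod_i a_ib_i$. Hence, for each non-trivial word, Theorem~\ref{thm} holds in all but finitely many characteristics. Some exceptions are necessary, since in characteristic $p$ the word $x^p$ takes no non-trivial unipotent value on $\PSL_2$.
\end{remark}

\end{document}
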